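\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{\epsilon}
\def\a{\alpha}
\def\G{\Gamma}
\def\id{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Parametrization of triangulated manifolds]{Quasisymmetric parametrization of triangulated manifolds with the sharp H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L10; Secondary 57Q15, 57Q25, 30C65}
\keywords{noncombinatorial triangulation, quasisymmetric map, snowflake}

\begin{abstract}
We prove that every triangulation of a closed manifold of dimension $n\geq5$, combinatorial or not, is quasisymmetric to a Lipschitz manifold. If $k$ is the least dimension of a simplex of codimension at least $3$ whose link is not simply connected, then the quasisymmetric map can be chosen $\a$-H\"older exactly when $\a<k/(n-2)$.
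\end{abstract}

\maketitle

\section{Introduction}

A \emph{triangulated manifold} is a finite simplicial complex $X$ whose underlying space is a closed connected topological $n$-manifold. We give $X$ the length metric in which every simplex is regular with unit edges. A simplex is called \emph{singular} if it has codimension at least $3$ and its link is not simply connected. By the theorems of Edwards \cite{Ed} and Cannon \cite{Ca}, singular simplices occur in every dimension $n\geq5$. The basic example is the double suspension $H*S^1$ of a homology $3$-sphere $H$ with $\pi_1H\neq1$, which is homeomorphic to $S^5$.

Siebenmann and Sullivan \cite{SS} observed that there are no bi-Lipschitz coordinates near a singular simplex. For the double suspension, a homeomorphism onto $S^5$ cannot even be H\"older continuous with exponent greater than $1/3$. Heinonen \cite[Section 4]{He} pointed to the problem of finding what other obstructions there are; see also \cite[Questions 12--14]{HS}, where quasisymmetric maps are considered, and the survey \cite{DPT}. For several other wild metric manifolds, quasisymmetric parametrizations are known not to exist \cite{Se,HW,PW}.

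Here we determine the optimal H\"older exponent, and we do so for an arbitrary triangulated manifold. In this generality singular simplices of different dimensions may meet, and their links need not be manifolds.

\begin{thm}\label{thm:main}
Let $X$ be a triangulated manifold of dimension $n\geq5$ and let $M$ be a Lipschitz manifold homeomorphic to $X$. Then $X$ is quasisymmetric to $M$. If $X$ has singular simplices and $k$ is their least dimension, then an $\a$-H\"older quasisymmetric homeomorphism $f\colon X\to M$ exists if and only if
\[ \a<\frac{k}{n-2}.\]
Moreover, $f$ can be chosen with Lipschitz inverse and arbitrarily close to any given homeomorphism.
\end{thm}

A \emph{Lipschitz manifold} is a metric space that is locally bi-Lipschitz to $\R^n$, for example a Riemannian manifold. By Sullivan's theorem \cite{Su}, such an $M$ exists for every $X$.

We make two comments on the statement. First, $1\leq k\leq n-4$, and for $\a>k/(n-2)$ there is no $\a$-H\"older homeomorphism at all. At the critical exponent we exclude only the quasisymmetric ones. Second, the proof determines $f$ up to bi-Lipschitz distortion. There is a weight $w$, a product of powers of the distances to the simplices, such that
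\begin{equation}\label{eq:main}
\dist(f(x),f(y))\simeq\Big(\int_{B(x,|x-y|)}w^n\Big)^{1/n}.
\end{equation}
Thus a conformal deformation of Grushin type, in the form introduced by David and Semmes \cite{DS}, turns $X$ into a Lipschitz manifold.

Theorem \ref{thm:main} gives a quasisymmetric version of the Hauptvermutung for manifolds.

\begin{cor}
Homeomorphic triangulated manifolds of dimension $n\neq4$ are quasisymmetrically equivalent. In particular, every triangulation of $S^n$, $n\neq4$, is quasisymmetric to the round sphere.
\end{cor}

The case $n\leq3$ is classical, and the first assertion fails for $n=4$ by the work of Donaldson and Sullivan \cite{DoS}. The next special case shows that the bound $1/3$ above cannot be lowered.

\begin{cor}
Let $H$ be a closed PL manifold with the homology of $S^m$, $m\geq3$, and with $\pi_1H\neq1$. For $k\geq1$, there is an $\a$-H\"older quasisymmetric map of $H*S^k$ onto $S^{m+k+1}$ if and only if $\a<k/(m+k-1)$.
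\end{cor}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
Near a $k$-simplex, $X$ is the product of a cone with $\R^k$. The main task is to construct a quasisymmetric chart of this product that is snowflaking on $\R^k$. We follow the scheme that Romney and Vellis \cite{RV} used for the Grushin plane, after Bonk and Heinonen \cite{BH} and Wu \cite{Wu}. A tube is replaced by a thinner core made of finitely many kinds of blocks, this is iterated, and different steps are alternated so that the accumulated scaling stays within a bounded factor of a prescribed rate.

The alternation is used twice in Section \ref{sec:snow}. Our cores are wild in only one direction of $\R^k$, so we let the $k$ directions take turns. We also switch, block by block, between a weak and a strong stretching, by a local form of the greedy rule of \cite[Lemma 4.1]{RV}.

The cores are built in Section \ref{sec:blocks}. They lie along a cubical skeleton of codimension $2$, which accounts for the number $n-2$. Their blocks are not similar to the original ones, and we keep the distortion from accumulating by means of the corrugations of Nash \cite{Na}. In Section \ref{sec:proof} the charts are assembled by induction over the simplices, and the exponent is shown to be sharp. The topological lemma behind the cores is proved in Section \ref{sec:app}.

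\section{Preliminaries}\label{sec:prelim}

An embedding $f$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $|x-y|\leq t|x-z|$ implies $|f(x)-f(y)|\leq\eta(t)|f(x)-f(z)|$. The symbols $\lesssim$ and $\simeq$ denote inequality and equality up to constant factors. The \emph{dilatation} of a linear isomorphism $L$ is $\|L\|\|L^{-1}\|$.

By a \emph{homology $m$-sphere} we mean a finite $m$-dimensional complex $H$ with the homology of $S^m$, in which the link of each $i$-simplex has the homology of $S^{m-i-1}$. For $m\leq3$ it is a PL manifold. All links in a triangulated manifold are homology spheres, and for $n\geq3$ the links of vertices are simply connected.

We use the following results. To \emph{approximate} means to approximate within any given positive continuous error function. An approximation made on an open subset can therefore be extended by the original map.

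\begin{enumerate}
\item[(T1)] If $H$ is a homology $m$-sphere and $m\geq3$, then $H\times\R$ is a manifold and $H*S^1$ is homeomorphic to $S^{m+2}$ \cite{Ca,Ed}.
\item[(T2)] If $H$ is also simply connected, there is a cell-like map $S^m\to H$, by \cite{Q} and the topological Poincar\'e conjecture. A cell-like map between closed manifolds of dimension at least $5$ can be approximated by homeomorphisms \cite{Si}.
\item[(T3)] Let $h$ be a homeomorphism between Lipschitz manifolds without boundary of dimension at least $5$, locally bi-Lipschitz near a closed set $E$. Then $h$ can be approximated by locally bi-Lipschitz homeomorphisms equal to $h$ on $E$ \cite{Su,TV}.
\item[(T4)] The same holds for smooth manifolds $U$ and diffeomorphisms, provided that successive natural obstructions in the groups $H^i(U,E;\pi_i(\mathrm{TOP/O}))$ vanish. The coefficient groups are finite, and are zero for $i\leq2$ \cite[Essays I, IV, V]{KS}.
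\item[(T5)] If $\dim U\geq5$, a PL structure on $U\times\R$ is carried to a product structure by an arbitrarily small isotopy, relative to a closed set near which it is already a product \cite[Essay I]{KS}. The absolute statement also holds for open $4$-manifolds $U$; see \cite[Section 8.7]{FQ} and \cite{Go}.
\end{enumerate}

For a weight $w$ on an $n$-dimensional polyhedron, let $d\mu=w^nd\mathcal H^n$ and
\[\delta_w(z,z')=\mu(B(z,|z-z'|))^{1/n}.\]
A \emph{$w$-chart} is an embedding $f$ of an open set into $\R^n$ with $|f(z)-f(z')|\simeq\delta_w(z,z')$. We say that $w$ is \emph{Euclidean} at a point if, near that point, $\mu$ is doubling and there is a $w$-chart. Transition maps between $w$-charts are bi-Lipschitz.

Let $C$ be the infinite Euclidean cone over a piecewise spherical homology $m$-sphere $H$, let $o$ be its vertex, and let $C_r=B(o,r)$. Our model space is a manifold of the form
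\[Y=C\times\R^k,\qquad n=m+1+k\geq5.\]
For $z=(x,t)\in Y$ put $\rho(z)=|x-o|$. The set $\{\rho=0\}$ is the \emph{axis}. We fix a weight $w_0$ on $Y$ that is invariant under dilations and under translations in $t$, and is Euclidean off the axis. For $a>k/n$ let $w=\rho^{a-1}w_0$. Then $\mu$ is locally finite and, for each fixed $c>0$,
\begin{equation}\label{eq:mu}
\begin{aligned}
\mu(B(z,r))&\simeq r^{na}&&\text{if } r\geq c\rho(z),\\
\mu(B(z,r))&=\rho^{na}\mu(B(z/\rho,r/\rho))&&\text{if }\rho=\rho(z)>0.
\end{aligned}
\end{equation}
Hence $\mu$ is doubling. Off the axis, $w$-charts and $w_0$-charts are locally the same.

\begin{lem}\label{lem:chart}
Let $f$ be an embedding of a neighbourhood of $(o,0)$ into $\R^n$. Suppose that, for some $c\in(0,1)$,
\begin{enumerate}
\item $|f(z)-f(z')|\simeq\delta_w(z,z')$ whenever $|z-z'|\leq c\rho(z)$;
\item $|f(z)-f(z')|\simeq|z-z'|^a$ for $z,z'$ on the axis.
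\end{enumerate}
Then $w$ is Euclidean at every point of $Y$.
\end{lem}

\begin{proof}
Summing (1) along a ray gives $|f(x,t)-f(o,t)|\lesssim|x-o|^a$. Let $z,z'$ be near $(o,0)$, with $\rho(z)\geq\rho(z')$ and $|z-z'|>c\rho(z)$. By (2), $|f(z)-f(z')|\lesssim|z-z'|^a$, and the reverse inequality holds when $|z-z'|/\rho(z)$ is large. When this ratio is bounded, we use that $f(B(z,c\rho(z)))$ omits $f(z')$ and, by (1) and invariance of domain, contains a ball about $f(z)$ of radius comparable to $\rho(z)^a$. By \eqref{eq:mu}, $f$ is a $w$-chart near $(o,0)$.
\end{proof}

\section{Basic geometric constructions}\label{sec:blocks}

In this section $k\geq1$, $m\geq3$ and $d=m+2$. We construct two kinds of homeomorphisms of $Y$. The first places a tube along a cubical skeleton, and the second makes a given map almost conformal on that skeleton.

\subsection{Definitions and notation}
Write $S^1=\R/\Z$. By (T1), $C\times S^1\cong(H*S^1)\setminus H$ admits an open embedding $u$ into $\R^d$. Let $\gamma=u(\{o\}\times S^1)$. After a dilation, $u(C_1\times S^1)$ contains the closed $10d$-neighbourhood of $\gamma$. Since $\gamma$ separates no open ball, a small homeomorphism moves it off the lines on which $d-1$ coordinates belong to $\frac12+\Z$. Hence we may fix $r_0<1$ and $\e_0>0$ so that each point of
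\[\Omega=u(C_{r_0}\times S^1)\]
is within distance $1$ of $\gamma$ and has two coordinates within $\frac12-\e_0$ of integers.

The local homeomorphism $u\times\id\colon Y\to\R^d\times\R^{k-1}$ defines a smooth structure on $Y$, the \emph{product structure}. Apply (T3) to the identity of $\{\rho>1\}/\Z^k$. Precomposing $u\times\id$ with the resulting periodic homeomorphism, we get a local homeomorphism $\hat u\colon Y\to\R^n$ that equals $u\times\id$ on $\{\rho\leq1\}$ and is locally a $w_0$-chart on $\{\rho>1\}$. The Euclidean metric pulls back under $\hat u$ to a $\Z^k$-invariant \emph{flat metric} $G_0$. Derivatives of maps $Y\to Y$ are taken in the coordinates $\hat u$.

Let $Z$ be the set of points of $\{\rho\leq1\}$ at which at least two of the first $d$ coordinates of $\hat u$ are integers.

\subsection{Blocks}\label{sec:pump}
A \emph{block} of radius $r$ is a topological embedding $e\colon C_r\times[0,1]\to\R^d$. Its \emph{interior} is $e(C_r\times(0,1))$, its \emph{axis} is $\G=e(\{o\}\times[0,1])$, and its \emph{fiber} at $z=e(o,t)$ is the map $e_z=e(\cdot,t)$. An embedding $p\colon U\to\R^d$ \emph{respects} $e$ if $p^{-1}(\G)=\G\cap U$ and
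\[p(e_z(x))=e_{p(z)}(x)\]
whenever $e_z(x)$ lies in a suitable neighbourhood of $\G\cap U$.

Write points of $\R^d$ as $(v,y)\in\R^{d-1}\times\R$. A map is \emph{vertical} if it preserves $v$. For $0<\tau<\e/4$, fix a homeomorphism $S(v,y)=(v,\varsigma(y))$ with $\varsigma(y)=y$ for $y\leq-\e/2$ and $\varsigma(y)=y+\tau$ for $y\geq-\e/4$.

\begin{lem}\label{lem:pump}
Let $V\subset\R^{d-1}$ be a compact $(d-1)$-manifold and $W=V\times(-\e,\e)$. Suppose that $\overline W$ lies in the interior of a block $e$ whose axis misses $\partial V\times[-\e,\e]$. Then there are $\eta\in(0,\tau/4)$ and homeomorphisms $\theta,\chi$ of $\R^d$, compactly supported in $\inte W$ and in $\inte W\cap\{y<\tau-\eta\}$ respectively, such that $p=\chi\circ S$ respects $\theta\circ e$ on $\inte W\cap\{y<\eta\}$.
\end{lem}

The proof is postponed to Section \ref{sec:app}. The lemma allows us to stretch space without creating long blocks, as we now explain. Replace $e$ by $\theta\circ e$, and suppose that $\G\cap\{|y|\leq\e\}\subset\overline W$. Let $T$ be the vertical translation by $\tau$. Since $p=T$ on $\{y\geq-\eta\}$, induction on $q\geq1$ gives
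\begin{equation}\label{eq:pump}
\begin{aligned}
p^q\G\cap\{y<\tau+\eta\}&=\G\cap\{y<\tau+\eta\},\\
p^q\G\cap\{y>\tau-\eta\}&=T(p^{q-1}\G\cap\{y>-\eta\}).
\end{aligned}
\end{equation}
Decrease the radius so that all fibers have diameter less than $\eta/2$ and $p\circ e_z=e_{p(z)}$ for all $z\in\G\cap\{y\leq\eta/2\}$. This radius does not depend on $q$, and \eqref{eq:pump}, with $\eta/2$ in place of $\eta$, then holds for the fibers too. Thus $p^q\circ e$ is obtained from $e$ by inserting $q$ copies of the part whose axis lies in $\{0\leq y\leq\tau\}$.

Cut $\G$ into finitely many arcs of diameter less than $\eta/10$, in such a way that $T$ matches the cut points in $\{|y|<\eta/2\}$ with those in $\{|y-\tau|<\eta/2\}$. By \eqref{eq:pump}, these cut points determine a subdivision of each $p^q\G$. We conclude:
\begin{enumerate}
\item[($*$)] Up to a change of the parameter $t$, every $p^q\circ e$ is a chain of blocks, each of which is the image under a power of $T$ of a block from a finite set independent of $q$.
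\end{enumerate}

\subsection{Cores}
We now apply ($*$) in all $d$ coordinate directions.

\begin{lem}\label{lem:core}
There are $r\in(0,r_0]$ and a finite set $\mathcal E$ of blocks of radius $r$ with the following property. For each integer $N\geq10$ there are an integer $\ell$ with $10\leq\ell\lesssim N^m$, an orientation-preserving homeomorphism $\phi\colon\R/\ell\Z\to S^1$, and a homeomorphism $g$ of $\R^d$ compactly supported in $u(C_1\times S^1)$, such that
\begin{enumerate}
\item for each $q\in\Z$, the block $(x,t)\mapsto Ng(u(x,\phi(q+t)))$ is a translate of a member of $\mathcal E$;
\item each point of $g(\Omega)$ is within $d+1$ of $\gamma$ and has two coordinates within $1/(2N)$ of integers.
\end{enumerate}
\end{lem}

\begin{proof}
We construct homeomorphisms $g_0=\id,g_1,\dots,g_d$ of $\R^d$ with two properties. First, on a radius independent of $N$, the tube $g_i\circ u$ is a closed chain of $\Z^d$-translates of blocks from a finite set $\mathcal E_i$ independent of $N$. Second, $g_i=\varphi_1\times\dots\times\varphi_i\times\id$ outside $\Omega$, where each $\varphi_l$ is a homeomorphism of $\R$ satisfying
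\begin{equation}\label{eq:phi}
\varphi_l(q+y)=Nq+y\qquad(q\in\Z,\ |y|\leq\tfrac12-\e_0).
\end{equation}
To start, cut $u|C_{r_0}\times S^1$ into ten blocks.

Given $g_{i-1}$, let $y$ be the $i$-th coordinate. Choose $c$ within $\e_0/2$ of $\frac12$ so that the hyperplanes $\{y\in c+\Z\}$ avoid the endpoints of the axes of all members of $\mathcal E_{i-1}$. For each member and each of these hyperplanes meeting its axis, choose a compact manifold neighbourhood $V$ of the intersection, within the hyperplane and within the interior of the block. There are finitely many such $V$. So one $\e<\e_0/2$ satisfies the hypotheses of Section \ref{sec:pump} for all of them. Take $\tau<\e/4$ with $1/\tau\in\Z$ and apply Lemma \ref{lem:pump}.

Transfer the maps $\theta,\chi$ by translation to all blocks of the chain. These blocks have disjoint interiors. Hence the maps $\theta$ combine to one homeomorphism $\theta$, and for each hyperplane $\{y=q+c\}$ the maps $p$ combine to one homeomorphism $p_q$. On $\{q\leq y\leq q+1\}$, let $P$ be $p_q^{(N-1)/\tau}$ followed by the vertical translation by $(N-1)q$. Then $P$ is a homeomorphism of $\R^d$, and $g_i=P\circ\theta\circ g_{i-1}$ has the second property. It has the first by ($*$), since there are only finitely many multiples of $\tau$ modulo $1$.

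Let $\Phi=\varphi_1\times\dots\times\varphi_d$. Then $\Phi^{-1}g_d$ is the identity outside $\Omega$. The map $N^{-1}\Phi$ is a composition of $d$ maps, each of which slides points along the unit segments joining consecutive integer hyperplanes. Damp each sliding linearly, leaving it unchanged on segments within $d+1$ of $\gamma$ and suppressing it on those at distance at least $d+2$. We obtain a homeomorphism $\Phi'$, compactly supported in $u(C_1\times S^1)$, that equals $N^{-1}\Phi$ on $\Omega$. Put $g=\Phi'\Phi^{-1}g_d$. Then (1) holds, and (2) follows from \eqref{eq:phi}.

Finally, the $\ell$ blocks in (1) have disjoint interiors and volumes bounded below. By (2), they lie in a set of volume $\lesssim N^{d-2}=N^m$.
\end{proof}

\subsection{Bi-Lipschitz maps between tubes}
Let $\Pi\colon Y\to Y$ permute $t_1,\dots,t_k$ cyclically. Given $N$ and $\ell$ as above, put
\begin{equation}\label{eq:lambda}
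\lambda=(\ell N^{k-1})^{1/k},\qquad\text{so that}\qquad 10\leq\lambda\lesssim N^{(n-2)/k}.
\end{equation}
Define $A\colon Y\to Y$ by letting $A^{-1}$ be $\Pi$ followed by
\[(x,t_1,\dots,t_k)\mapsto(x/\lambda,\ t_1/\ell,\ t_2/N,\dots,t_k/N).\]
Each $t_i$ occupies the first place once in $k$ steps, so $A^k$ is the dilation by $\lambda^k$.

\begin{lem}\label{lem:Psi}
There is $b\geq1$ such that for every $N\geq10$ there is a homeomorphism $\Psi$ of $Y$ with the following properties.
\begin{enumerate}
\item $\Psi\circ A$ is the identity on $\{\rho\geq2\}$ and changes $t$ by a bounded amount. On each set $\{\rho\leq\mathrm{const}\}$, $\Psi$ is uniformly locally bi-Lipschitz in the flat metric. These bounds may depend on $N$.
\item On $\{\rho<4\}$ the map $\Psi$ is smooth, takes values within flat distance $1/N$ of $Z$, and satisfies
\[\|D\Psi\|\leq b/N,\qquad\|D^2\Psi\|\leq b/N,\qquad\|(D\Psi)^{-1}\|\leq bN.\]
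\end{enumerate}
\end{lem}

\begin{proof}
Choose a homeomorphism $C\times\R/\ell\Z\to C\times S^1$ equal to $(rx/7,\phi(t))$ for $\rho\leq7$ and to $(x/\lambda,t/\ell)$ for $\rho\geq\lambda$. Follow it by $u^{-1}gu$, and lift the result to a homeomorphism $\psi$ of $C\times\R$ given by the same formula for $\rho\geq\lambda$.

We make $\psi$ smooth on $C_7\times\R$, for the structure defined by $u$, without changing the image of this set. Apply (T4) first on each $C_7\times(q-\frac13,q+\frac13)$, and then on each $C_7\times(q,q+1)$ relative to its first and last quarters. The obstruction groups vanish. Up to translations, $Nu\circ\psi$ has only finitely many restrictions to these sets, independently of $N$, and we make the same choice for equal restrictions. By compactness, $\psi$ now satisfies bounds as in (2) on $\{\rho\leq6\}$.

Next regard $\Pi$ as a map of $\{\rho<6\}/\Z^k$ from the flat structure to the product structure. This manifold is homotopy equivalent to a torus. The obstructions in (T4) have finite coefficients, so they are killed one after another by finite covers. Hence there is a homeomorphism $\Pi'$ of $Y$, equivariant for a sublattice of finite index and independent of $N$, that equals $\Pi$ for $\rho\geq6$ and is a diffeomorphism of $\{\rho<6\}$ between the two structures.

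The map $(\psi\times N^{-1}\id)\circ\Pi'$ satisfies (2) and is smooth on $\{\rho<6\}$. On $\{\rho>\lambda\}$ it equals $A^{-1}$. It is locally bi-Lipschitz there in the flat metric, because $A^{-1}$ is bi-Lipschitz in the cone metric, preserves $w_0$, and so is bi-Lipschitz for $\delta_{w_0}$. Pass to quotients by suitable sublattices and apply (T3) relative to $\{\rho\leq5\}\cup\{\rho\geq2\lambda\}$. The lift of the resulting map is $\Psi$, and the bounds in (1) follow from equivariance.
\end{proof}

\subsection{Corrugations}
Let $G$ be a smooth Riemannian metric on $\{\rho<4\}$, let $\vartheta\geq0$ be continuous, and let $\kappa>1$. At a given point, let $G_-$ and $G_+$ be the least and greatest $G$-lengths of a flat unit vector. The point is \emph{$\kappa$-good} for $(G,\vartheta)$ if $G_+<\kappa G_-$ and $\vartheta<\kappa G_-$.

\begin{lem}\label{lem:nash}
Let $E_0,E\subset Z$ be compact and let $U\subset\{\rho<2\}$ be a neighbourhood of $E$. If all points of $E_0$ are $\kappa$-good for $(G,\vartheta)$, there is a diffeomorphism $\nu$, compactly supported in $U\setminus E_0$, such that all points of $E\cup E_0$ are $\kappa$-good for $(\nu^*G,\vartheta)$.
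\end{lem}

\begin{proof}
Stratify $Y$ according to which of the first $d$ coordinates of $\hat u$ are integers. We treat the strata $\Sigma$ meeting $Z$ in order of increasing dimension, adding $E\cap\Sigma$ to $E_0$ after each step. When $\Sigma$ is reached, the points of $E\cap\Sigma$ that are not good form a compact set. Choose a smooth function $\zeta$, compactly supported in $\Sigma\cap U\setminus E_0$ and so large on this set that all points of $E\cap\Sigma$ are good for $G'=G+\zeta^2G_0$. Here we use that adding a multiple of $G_0$ preserves goodness.

On $T\Sigma$ we have $G'-G=\sum_i\zeta^2dy_i^2$, where the $y_i$ are the flat coordinates along $\Sigma$. The normal bundle of $\Sigma$ is trivial of rank at least $2$. Take $G$-orthonormal normal fields $\xi_1,\xi_2$. As in \cite{Na}, for large $L$ the map
\[z\mapsto\exp_z\big(L^{-1}\zeta\,(\xi_1\cos Ly_i+\xi_2\sin Ly_i)\big)\]
is an embedding, isotopic to the inclusion, that increases the induced metric by $\zeta^2dy_i^2+O(1/L)$. Do this successively for each $i$ and extend the isotopies. We get a diffeomorphism $\nu_1$, supported near the support of $\zeta$, such that $G_1=\nu_1^*G$ is as close as we wish to $G'$ on $T\Sigma$.

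Along $\Sigma$, let $P$ be the linear map that fixes $T\Sigma$, takes its $G'$-orthogonal complement isometrically to its $G_1$-orthogonal complement, and induces a $G'$-positive self-adjoint map of $TY/T\Sigma$. It is the identity off a compact set, and the linear path from the identity to $P$ consists of isomorphisms. By uniqueness of tubular neighbourhoods, $P$ is the derivative of a diffeomorphism $\nu_2$ that fixes $\Sigma$ and is supported near that compact set. Then $(\nu_1\nu_2)^*G$ is close to $G'$ on all of $TY|\Sigma$, which completes the step.
\end{proof}

A homeomorphism $h$ of $Y$ is \emph{$K$-regular} if on $\{\rho<4\}$ it is a local diffeomorphism with dilatation at most $K$ and $\|D^2h\|\leq K\|Dh\|$. A \emph{cube} is a set $Q=q+[0,1]^k$ with $q\in\Z^k$, and $(x,t)$ \emph{lies over} $Q$ if $t\in Q$. Put $s_h(Q)=\|Dh(o,q)\|$. Since $\log\|Dh\|$ is locally $K$-Lipschitz,
\begin{equation}\label{eq:harnack}
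\|Dh\|\simeq s_h(Q)\quad\text{on the part of }\{\rho\leq3\}\text{ over }3Q,
\end{equation}
with constants depending only on $K$. Here $3Q$ is the concentric triple.

\begin{lem}\label{lem:uniform}
For each $K$ there is $\Lambda_0$, and for each $K,\Lambda_1$ there is $K'$, with the following property. Let $h$ be $K$-regular and let $\mathcal Q$ be a family of cubes. There is a diffeomorphism $\nu$ of $Y$, supported in $\{\rho<2\}$, such that $\|D\nu\|$, $\|(D\nu)^{-1}\|$, $\|D^2\nu\|$ and the change in $t$ are at most $K'$, and such that at each point of $Z$ over a cube $Q$,
\begin{enumerate}
\item $D(h\circ\nu)$ has dilatation less than $2$;
\item $\|D(h\circ\nu)\|\geq\Lambda_1s_h(Q)$ if $Q\in\mathcal Q$;
\item $\|D(h\circ\nu)\|\leq\Lambda_0s_h(Q)$ if $Q$ meets no cube of $\mathcal Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Color the cubes by the class of $q$ modulo $3$. We make two passes through the $3^k$ colors. Fix $1<\kappa_0<\kappa_1<\dots<2$, with one increase for each round.

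In the first pass, $\vartheta=0$ and initially $G=h^*G_0$. Suppose that before round $i$ the points of $Z$ over the cubes already treated are $\kappa_i$-good. For a cube $Q$ of the current color, let $E$ be the part of $Z$ over $Q$, and let $E_0$ be the part over the treated cubes that meet $Q$. Let $U$ be the part of $\{\rho<2\}$ over $\inte 2Q$. The sets $U$ of one color are disjoint.

Translate $Q$ to the origin and normalize lengths by $s_h(Q)$. By \eqref{eq:harnack} and the bounds from the earlier rounds, the metrics $G$ that can arise on $U$ are uniformly positive, bounded and equicontinuous. For each pattern of treated neighbours, choose a finite net among them, and apply Lemma \ref{lem:nash} with $\kappa_i$ to each member of the net. If two metrics agree up to a factor close to $1$, so do their pullbacks by any diffeomorphism. Hence, for a fine enough net, one of these finitely many diffeomorphisms makes $E\cup E_0$ consist of $\kappa_{i+1}$-good points. The first pass thus gives (1), with bounds depending only on $K$. It also gives the inequality in (3) for all cubes, and this defines $\Lambda_0$.

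In the second pass take
\[\vartheta(x,t)=\Lambda\,\|Dh(x,t)\|\max\{0,1-\dist(t,\textstyle\bigcup\mathcal Q)\}.\]
This vanishes over the cubes that meet no cube of $\mathcal Q$. We regard those cubes as already treated, so that (3) persists. The same argument applies, since the last factor of $\vartheta$ has finitely many local forms and the normalized function $\log\|Dh\|$ can be included in the data approximated by the net. By \eqref{eq:harnack}, (2) holds when $\Lambda$ is a suitable multiple of $\Lambda_1$.
\end{proof}

\section{Quasisymmetric snowflaking charts}\label{sec:snow}

The next proposition provides the charts along singular simplices. We keep the assumptions of Section \ref{sec:blocks}.

\begin{prop}\label{prop:snow}
If $k/n<a_0<k/(n-2)$, there is $a\in(a_0,1]$ such that $\rho^{a-1}w_0$ is Euclidean at every point of $Y$.
\end{prop}

In Section \ref{sec:iter} we iterate the maps of Section \ref{sec:blocks}, and in Section \ref{sec:limit} we pass to the limit.

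\subsection{The iteration}\label{sec:iter}
The order in which the constants are chosen matters. Take $b$ from Lemma \ref{lem:Psi} and set $K=3b^2$. Take $\Lambda_0$ from Lemma \ref{lem:uniform}, set $\Lambda_1=4b^2\Lambda_0$, and take the corresponding $K'$. There is then $K''$ such that every map $h\circ\nu$ in that lemma is $K''$-regular. None of these constants depends on $N$. For large $N$ define $\beta$ and $a$ by
\[\beta=2b\Lambda_0/N=\lambda^{-a}.\]
By \eqref{eq:lambda}, $\liminf_{N\to\infty}a\geq k/(n-2)$. Fix $N$ so large that $\beta<1$, $a>a_0$ and $N\geq K''b$. We also require that, within flat distance $1/N$ of any $z\in Z$, the matrix $D(h\circ\nu)$ has dilatation less than $3$ and norm within a factor $2$ of its norm at $z$. From now on, constants may depend on $N$.

Let $h_0=\id$. Given a $K$-regular map $h_j$, put $r_j(Q)=\beta^{-j}s_{h_j}(Q)$. Apply Lemma \ref{lem:uniform} to the family of cubes that lag behind,
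\[\mathcal Q_j=\{Q:r_j(Q)<1\},\]
and let $\nu_j$ be the resulting diffeomorphism. Set $h_{j+1}=h_j\circ\nu_j\circ\Psi$.

\begin{lem}\label{lem:iter}
Every $h_j$ is $K$-regular, and $\|Dh_j\|\simeq\beta^j$ on $\{\rho\leq3\}$, uniformly in $j$.
\end{lem}

\begin{proof}
Put $h=h_j\circ\nu_j$. On $\{\rho<4\}$, the dilatation of $h_{j+1}$ is at most $3b^2$, and
\[\frac1{bN}\|Dh\circ\Psi\|\leq\|Dh_{j+1}\|\leq\frac bN\|Dh\circ\Psi\|.\]
Moreover,
\[\|D^2h_{j+1}\|\leq\Big(\frac{K''b^2}{N^2}+\frac bN\Big)\|Dh\circ\Psi\|\leq2b^2\|Dh_{j+1}\|.\]
So $h_{j+1}$ is $K$-regular.

Let $Q'=q'+[0,1]^k$. The point $\Psi(o,q')$ is within $1/N$ of a point of $Z$ over some cube $Q$. The ratio $r_{j+1}(Q')/r_j(Q)$ is always comparable to $1$. By the choice of $\beta$ and $\Lambda_1$, it is at least $1$ if $r_j(Q)<1$. It is at most $1$ unless $Q$ meets a cube of $\mathcal Q_j$, and in that case $r_j(Q)\lesssim1$ by \eqref{eq:harnack}. Hence, for a constant $c_0$,
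\[\min\{r_j(Q),c_0^{-1}\}\leq r_{j+1}(Q')\leq\max\{r_j(Q),c_0\}.\]
The claim follows by induction and \eqref{eq:harnack}.
\end{proof}

\subsection{The limit map}\label{sec:limit}
Put $f_j=h_j\circ A^j$. Distances in the target of these maps are flat distances.

\begin{proof}[Proof of Proposition \ref{prop:snow}]
We have $f_{j+1}=h_j\circ\omega_j\circ A^j$, where $\omega_j=\nu_j\Psi A$ is the identity on $\{\rho\geq2\}$ and changes $t$ by at most a constant $c_1$. Thus $f_{j+1}=f_j$ on $\{\rho\geq2\lambda^{-j}\}$, and by Lemma \ref{lem:iter} the two maps differ by $\lesssim\beta^j$ elsewhere. So $f_j$ converges uniformly to a continuous map $f$, which is injective off the axis.

Since $A^{-1}$ contracts $t$ by a factor of at least $10$, each composition $\omega_j(A^{-1}\omega_{j+1}A)(A^{-2}\omega_{j+2}A^2)\cdots$ changes $t$ by at most $2c_1$. Therefore, for $z$ on the axis and all $j$,
\begin{equation}\label{eq:nest}
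f(z)\in h_j\big(\{\rho\leq2,\ |t-t(A^jz)|\leq2c_1\}\big).
\end{equation}
A point off the axis is mapped into $h_j(\{\rho>2\})$ for large $j$, so its image differs from $f(z)$.

Let $z\neq z'$ be nearby points of the axis. Choose a multiple $j$ of $k$ with
\[4c_1+1\leq\lambda^j|z-z'|<(4c_1+1)\lambda^k.\]
By \eqref{eq:nest}, $f(z)$ and $f(z')$ are the images under $h_j$ of two points of $\{\rho\leq2\}$ whose flat distance is comparable to $1$. The map $h_j$ is injective and, by Lemma \ref{lem:iter}, it scales distances by a factor comparable to $\beta^j$ on flat balls of a fixed radius. Hence
\[\dist(f(z),f(z'))\simeq\beta^j\simeq|z-z'|^a.\]
It follows that $f$ is injective and, by the triangle inequality, that $a\leq1$.

Now let $\rho(z)>0$ be small, and choose a multiple $j$ of $k$ with $3\leq\lambda^j\rho(z)<3\lambda^k$. On $B(z,\rho(z)/3)$ we have $f=h_j\circ A^j$. Write
\[h_j=h_{j-k-1}\circ(\nu_{j-k-1}\Psi)\circ\dots\circ(\nu_{j-1}\Psi).\]
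The last $k+1$ factors map $\{\rho\leq3\lambda^{k+1}\}$ onto $\{\rho\leq3\}$ and are uniformly locally bi-Lipschitz. On $\{2\leq\rho\leq3\lambda^{k+1}\}$ the flat distance is uniformly locally comparable to $\delta_w$, where $w=\rho^{a-1}w_0$. Finally, the dilation $A^j$ multiplies $\delta_w$ by $\lambda^{ja}=\beta^{-j}$. Thus $\dist(f(z),f(z'))\simeq\delta_w(z,z')$ when $|z-z'|\leq c\rho(z)$, for a small constant $c$. Lemma \ref{lem:chart}, applied to $\hat u\circ f$ near $(o,0)$, finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first construct charts along the simplices that are not singular. The existence statements are then proved in Section \ref{sec:exist}, and the sharpness in Section \ref{sec:sharp}.

\subsection{Simply connected links}
A simplex that is not singular may be a face of a singular one. To handle it without any loss in the exponent we use closed hyperbolic manifolds, following an idea of Sullivan \cite{Su}.

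\begin{lem}\label{lem:tame}
If $k\geq0$, $m\geq3$ and $H$ is simply connected, then $w_0$ is Euclidean at every point of $Y$.
\end{lem}

\begin{proof}
Dividing the length element by $\rho$ turns $\{\rho>0\}$ into the product $H\times\mathbb H^{k+1}$, where $(t,\rho)$ are upper half-space coordinates. The weight $w_0$ depends only on the first factor. Let $\mathcal B$ be a closed hyperbolic $(k+1)$-manifold, or a circle if $k=0$. The $w_0$-charts make $H\times\mathcal B$ a Lipschitz manifold. By (T2) and (T3), there is a bi-Lipschitz homeomorphism $H\times\mathcal B\to S^m\times\mathcal B$ that changes the second coordinate very little. It lifts to a homeomorphism
\[f\colon H\times\mathbb H^{k+1}\to S^m\times\mathbb H^{k+1}=\R^n\setminus\R^k\]
that is uniformly locally bi-Lipschitz for these structures and moves the second coordinate a bounded distance. So $f$ changes $\rho$ by a bounded factor and $t$ by $\lesssim\rho$. It therefore extends by the identity on the axis, and it satisfies the hypotheses of Lemma \ref{lem:chart} with $a=1$.
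\end{proof}

\subsection{Existence}\label{sec:exist}
Let $\a<\dim\sigma/(n-2)$ for every singular simplex $\sigma$; if there is none, let $\a=1$. We choose numbers $a_\sigma\in[\a,1]$ by descending induction on the dimension of $\sigma$. They determine exponents $\gamma_\sigma$ and a weight $w$ on $X$ by
\[\sum_{\sigma'\supseteq\sigma}\gamma_{\sigma'}=a_\sigma-1,\qquad w=\prod_{\gamma_\sigma\neq0}\dist(\cdot,\sigma)^{\gamma_\sigma}.\]
Near an interior point of $\sigma$, the factors with $\sigma'\not\supseteq\sigma$ are comparable to $1$. The inductive claim is that $w$ is Euclidean at such a point, and that for small balls near it,
\begin{equation}\label{eq:growth}
r^n\lesssim\mu(B(x,r))\lesssim r^{n\a}.
\end{equation}

If $\sigma$ has codimension at most $3$, its link is a PL sphere. We take $a_\sigma=1$ and use a PL chart.

Otherwise, a neighbourhood of the point is isometric to a neighbourhood of $(o,0)$ in $Y=C\times\R^{\dim\sigma}$, where $C$ is the cone over the link of $\sigma$. The distances to the simplices containing $\sigma$ are homogeneous and independent of $t$. Hence $w\simeq\rho^{a_\sigma-1}w_0$, where $w_0$ is invariant under dilations and translations and involves only exponents already chosen. After a translation and a dilation, each point off the axis corresponds to an interior point of a simplex of larger dimension. So $w_0$ is Euclidean off the axis.

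If $\sigma$ is not singular, take $a_\sigma=1$ and apply Lemma \ref{lem:tame}. If $\sigma$ is singular, then $\dim\sigma\geq1$, and we take $a_\sigma\in(\a,1]$ from Proposition \ref{prop:snow}. In both cases $w$ is Euclidean at the point. The bounds \eqref{eq:growth} follow from \eqref{eq:mu}, the inductive hypothesis on $\{\rho=1\}$, and $\a\leq a_\sigma\leq1$.

The $w$-charts now form a Lipschitz atlas on $X$. By (T3), every homeomorphism $X\to M$ can be approximated by one, $f$, that is bi-Lipschitz for this atlas. By compactness, $f$ satisfies \eqref{eq:main} and $\mu$ is doubling. A doubling measure on a connected space is also reverse doubling, so $f$ is quasisymmetric. By \eqref{eq:growth}, $f$ is $\a$-H\"older and $f^{-1}$ is Lipschitz.

\subsection{Sharpness}\label{sec:sharp}
The first half of this argument is the general position argument of \cite{SS,He}. Let $\sigma$ be a singular $k$-simplex and $f\colon X\to M$ an $\a$-H\"older homeomorphism. Work in a bi-Lipschitz chart around a point of $f(\inte\sigma)$, and let $E$ be the part of $f(\sigma)$ in a small closed ball $B$. Since the link of $\sigma$ is not simply connected, there is a polygonal loop in $\inte B\setminus E$ that is essential in $B\setminus E$. Span it by a singular disc made of finitely many triangles.

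Every copy of this disc under a rigid motion close to the identity meets $E$. By Fubini's theorem, for each small rotation, the projection of $E$ along the plane of one of the rotated triangles has positive $(n-2)$-measure. So $E$ has projections of positive measure along a set of $2$-planes of positive measure. In particular $\mathcal H^{n-2}(E)>0$, and hence $\a\leq k/(n-2)$.

Suppose that $\a=k/(n-2)$ and that $f$ is quasisymmetric. Then $\mathcal H^{n-2}(E)<\infty$. By the Besicovitch--Federer projection theorem \cite[Theorem 18.1]{Ma}, $E$ meets a $C^1$ submanifold of dimension $n-2$ in a set of positive measure. Rescale $f|\sigma$ at a density point of that set. A subsequence converges to a quasisymmetric embedding $\R^k\to\R^n$ whose image contains an $(n-2)$-plane. This is impossible, since $k<n-2$. \qed

\section{Appendix}\label{sec:app}

It remains to prove Lemma \ref{lem:pump}. We cut $W$ along a hypersurface that crosses the block in fibers near the axis, simplify the two sides by trading handles as in \cite{Si2}, and then embed the lower side into itself. The last step takes the place of surgery in the middle dimension, which is not available when $d=5$.

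We may assume that $V$ is connected. Put $\pi=\pi_1W$ and $\partial W=\partial V\times(-\e,\e)$. For $E\subset W$ write $E^\circ=E\setminus\G$. We use the coordinates $(x,t)$ given by $e$.

\subsection{Cuts}
The manifold $C\setminus\{o\}$ has a PL manifold structure. For $m=3$ we use the polyhedral one. For $m\geq4$ one exists by (T5), since $C\times\R$ immerses in $\R^d$. Its product with $\R$ gives a PL structure on $\inte W^\circ$. By (T5) we can change this structure over an open collar of $\partial V$, so that there it is a product with $(-\e,\e)$. Shrinking $V$ within the collar, we may assume that $W^\circ$ is a PL manifold whose structure is a product in $y$ near $\partial W$ and a product in $t$ near $\G$.

A \emph{cut} is a decomposition $W=R\cup R^+$ into closed sets with compact common frontier $F=R\cap R^+$, such that
\begin{enumerate}
\item $R$ contains all points with $y$ near $-\e$, $R^+$ contains all points with $y$ near $\e$, and $R=\{y\leq0\}$ near $\partial W$;
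\item $F^\circ$ is a bicollared PL hypersurface of $W^\circ$;
\item $F\cap\G$ is finite, and near each of its points $R$ is $\{t\leq t_0\}$ or $\{t\geq t_0\}$.
\end{enumerate}
Cuts exist: approximate $y$ by a generic PL function that depends only on $t$ near $\G$, and take its zero set. The set $F$ has a bicollar that is given by $t$ near $\G$ and by $y$ near $\partial W$. Pushing along it gives an embedding $\kappa\colon R\to R\setminus F$ that respects $e$.

A \emph{bead} is a small set $\overline{C_{r'}}\times[t,t']$ in the interior of $R$. For $m\geq4$ we make it PL off $\G$ by an isotopy supported away from $\G$, using (T5). Its boundary is the suspension of $H$, which is homotopy equivalent to $S^{d-1}$. A \emph{finger} is a bead together with a thin regular neighbourhood of an arc joining it to $F^\circ$ in $R^\circ$. Transferring a bead or a finger from $R$ to $R^+$ gives a new cut. A finger is contractible and meets both the old and the new $F$ in contractible sets. So its removal changes none of the homotopy types of $R$, $R^+$ and $F$.

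\begin{lem}\label{lem:finger}
Suppose that $(R,F)$ is $1$-connected. Let $P\subset R^\circ$ be a compact polyhedron of dimension at most $d-2$, containing finitely many given paths with ends in $F^\circ$. After removing fingers disjoint from $P$, each of these paths is homotopic in $R^\circ$, relative to its ends, to a path in $F^\circ$.
\end{lem}

\begin{proof}
Close up each path by a path in $F^\circ$ to a loop that is trivial in $R$. By van Kampen's theorem, this loop is homotopic in $R^\circ$ to a finite product of loops $\omega\xi\omega^{-1}$, where $\xi$ lies in a copy of $H$ arbitrarily close to $\G$. Put the loops $\xi$ on the boundaries of disjoint beads missing $P$. By general position, the paths $\omega$ can be made disjoint arcs missing $P$. Remove the corresponding fingers. This does not change $\pi_1R^\circ$, and each $\omega\xi\omega^{-1}$ can now be deformed into $F^\circ$.
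\end{proof}

We combine this lemma with \emph{piping} \cite[Chapter 4]{Wa}. Let finitely many $q$-discs, $q\geq3$, be properly immersed in general position in a PL $2q$-manifold. A double point determines a path that comes from the boundary along one sheet and returns along the other. If this path can be deformed into the boundary, the double point can be pushed off across the boundary, near the deformed path.

\begin{lem}\label{lem:trade}
Let $2\leq i<d/2$. By removing from $R$ beads, fingers, and a regular neighbourhood of a compact polyhedron in $R^\circ$ of dimension at most $i$, we can arrange that $(R,F)$ is $i$-connected and that $\pi_{i+1}(R,F)$ is generated, as a module, by finitely many singular discs in $(R^\circ,F^\circ)$. The same holds for $R^+$.
\end{lem}

\begin{proof}
Choose a level $y_1$ below $F$ that is not the maximum of $y$ on any component of $\G\cap W$. Only finitely many components of $\G\cap R$ meet $\{y\geq y_1\}$. After removing beads above this level, each of them has an endpoint in $F$. The set $R\cap\{y\geq y_1\}$ is a deformation retract of $R$. Both it and $F$ are compact ANRs, so they have finite homotopy type \cite{We}. Hence there are a finite simplicial pair $(D,D_0)$ and a homotopy equivalence $\varphi\colon(D,D_0)\to(R,F)$ with image in $\{y\geq y_1\}$.

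\emph{Step 1: We move this model off $\G$.} Let $D'$ be a small polyhedral neighbourhood of $\varphi^{-1}(\G)$, and let $D''$ be the closure of its complement. On $D'$ write $\varphi=(\rho\xi,t)$, where $\xi\in H$ is defined when $\rho>0$. Form
\[\hat D=D''\cup(D'\times H),\]
gluing $z\in D'\cap D''$ to $(z,\xi(z))$, and let $\hat D_0$ be the preimage of $D_0$ under the projection $\hat D\to D$. Let $\hat\rho$ be a small positive function on $D'$ that equals $\rho$ on $D'\cap D''$. Define $\hat\varphi\colon(\hat D,\hat D_0)\to(R^\circ,F^\circ)$ to be $\varphi$ on $D''$ and $(z,\xi')\mapsto(\hat\rho(z)\xi',t(z))$ on $D'\times H$. As a map into $(R,F)$, it is homotopic to the projection followed by $\varphi$.

For each component of $D'$, choose one fiber $\{z\}\times H$ and attach a cylinder $H\times[0,1]$ to it. Map this cylinder into $R^\circ$ alongside $\G$, so that its free end goes to the link in $F$ of a point of $F\cap\G$. Up to homotopy we obtain a finite simplicial pair $(L,L_0)$ mapping to $(R^\circ,F^\circ)$, where $L_0$ consists of $\hat D_0$ and the free ends.

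We claim that $F\cup_{L_0}L\to R$ is $m$-connected. In this space each cylinder, together with a cone in $F$, is a cone on the chosen fiber. The fibers normally generate the kernels of the surjections $\pi_1\hat D\to\pi_1D$ and $\pi_1\hat D_0\to\pi_1D_0$. So the map is an isomorphism on $\pi_0$ and $\pi_1$, by van Kampen's theorem. Since $H$ has the homology of $S^m$, excision and the K\"unneth formula show that $H_q(\hat D,\hat D_0)\to H_q(D,D_0)$ is bijective for $q<m$ and onto for $q=m$, with any local coefficients on $D$. The cones contribute relative homology only in degree $m+1$. The claim follows from the Hurewicz theorem.

\emph{Step 2: We remove the $i$-skeleton.} Let $P$ be the union of the simplices of dimension at most $i$ that are not in $L_0$. Since $2i<d$, we may assume that $P$ is embedded in $R^\circ\setminus\partial W$ and meets $F$ only in $P\cap L_0$. Since $i+1\leq m$, the pair $(R,F\cup P)$ is $i$-connected, and its group $\pi_{i+1}$ is generated by the $(i+1)$-simplices of $L$.

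Remove a regular neighbourhood $\mathcal N$ of $P$, obtaining $(R',F')$. Then $F^\circ\cup\mathcal N$ is obtained from $F'^\circ$, up to homotopy, by attaching cells of dimension at least $d-i\geq i+1\geq3$. By excision and the Hurewicz theorem, $(R',F')$ is $i$-connected and $\pi_{i+1}(R',F')=\pi_{i+1}(R,F\cup P)$. Push the boundary of each generating simplex into $F'^\circ$, and make the simplex transverse to the centers of these cells. What remains is a singular $(i+1)$-disc with holes in $R'^\circ$, all of whose boundary spheres lie in $F'^\circ$. Join these spheres by arcs in the disc. By Lemma \ref{lem:finger}, after removing fingers the arcs can be deformed into $F'^\circ$. Cutting along them gives the required discs.
\end{proof}

\subsection{A self-embedding of the lower side}
From now on, homology has coefficients in $\Z\pi$. We write $W_0=V\times(-\e,y_1]$, where $y_1$ is below all the compact sets involved. Since $W_0\subset W$ is a homotopy equivalence,
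\begin{equation}\label{eq:exc}
H_q(R,W_0)=H_{q+1}(R^+,F).
\end{equation}

\begin{lem}\label{lem:self}
There are a cut with $(R,F)$ $2$-connected and $\pi_1R=\pi$, and an embedding $j\colon R\to R\setminus F$ with $j(F)$ bicollared, such that $j$ respects $e$, equals a power of $\kappa$ near $W_0\cup\partial W$, and induces zero on $H_*(R,W_0)$.
\end{lem}

\begin{proof}
Write $d=2s$ or $d=2s+1$. If $d$ is odd, apply Lemma \ref{lem:trade} with $i=s$, first to $R^+$ and then to $R$. If $d$ is even, apply it to $R^+$ with $i=s-1$. Then make the generators of $\pi_s(R^+,F)$ disjoint embedded discs, by Lemma \ref{lem:finger} and piping, and remove their neighbourhoods from $R^+$. Finally apply Lemma \ref{lem:trade} to $R$ with $i=s-1$.

In both cases $(R^+,F)$ is $s$-connected before $R$ is treated. It stays so, because beads and cells of dimension at least $s+1$ do not affect this. The pair $(R,F)$ becomes $(d-s-1)$-connected. In particular $F$, $R$ and $R^+$ are connected with fundamental group $\pi$. As $F^\circ$ is connected and $\pi_1F^\circ\to\pi$ is onto, every element of $H_{d-s}(R,F)$ is represented by a disc in $(R^\circ,F^\circ)$.

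The set $R\setminus F$ is a manifold and $F$ is collared, so Lefschetz duality holds. With \eqref{eq:exc}, it gives $H^q(R,F)=H_{d-q}(R,W_0)=0$ for $q>d-s$, for every coefficient module. Since $(R,F)$ is homotopy finite, its only homology module is $H_{d-s}(R,F)$, and this is finitely generated and stably free \cite[Lemma 2.3]{Wa}. The only homology module of $(R,W_0)$ is its dual $H_s(R,W_0)$.

\emph{Case I: $d=2s$.} Removing neighbourhoods of small unknotted proper $(s-1)$-discs from $R$, we make $H_s(R,F)$ free. By Lemma \ref{lem:finger} and piping, a basis is represented by disjoint embedded discs in $R^\circ$. Remove their neighbourhoods. As $s\geq3$, the fundamental groups are unchanged, and now $H_*(R,F)=0$. By duality $H_*(R,W_0)=0$, and we take $j=\kappa$.

\emph{Case II: $d=2s+1$.} Every class in $H_s(R,W_0)$ is represented by a sphere in $F^\circ$. Indeed, by \eqref{eq:exc} such spheres generate once $R^+$ has been treated. When $R$ is treated, they can be pushed into the new $F^\circ$. The only further generators needed are the boundaries of the $(s+1)$-cells in Step 2 above, which also lie in the new $F^\circ$. By duality and the dual basis lemma, there are therefore finitely many spheres $a_i$ in $F^\circ$ and $(s+1)$-discs $b_i$ in $(R^\circ,F^\circ)$ such that
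\begin{equation}\label{eq:dual}
z=\sum_i(z\cdot b_i)\,a_i\qquad\text{for all }z\in H_s(R,W_0).
\end{equation}
The dot denotes the intersection number in $\Z\pi$.

Choose small disjoint unknotted proper $s$-discs $D_i$ in $R^\circ\setminus\kappa(R)$. Each bounds, together with a disc in $F$, a half-disc $\Delta_i$ of dimension $s+1$. In $R^\circ\times[0,1]$, take the boundary connected sum of $D_i\times[0,1]$ with $b_i\times\{\frac12\}$, along the side $F^\circ\times[0,1]$. These are $(s+1)$-discs in a $(2s+2)$-manifold, and their projections to $R$ have dimension at most $s+1\leq d-2$. So Lemma \ref{lem:finger} and piping across the side make them disjoint and embedded. We keep the fingers away from the $a_i$ and $\Delta_i$, and choose $\kappa$ for the new cut so that its image misses the $\Delta_i$.

We now have a concordance from $\bigcup D_i$ to itself, of codimension $s+1\geq3$. In codimension at least $3$, a proper PL concordance of a compact manifold is ambient isotopic to the product concordance, with the bottom level fixed \cite{Hu}. We apply this in a compact neighbourhood, first on the side and then in the interior. It gives a homeomorphism $\Theta$ of $R\times[0,1]$ that takes the product concordance to ours. The map $\Theta$ preserves the top and the side, and it is the identity on $R\times\{0\}$ and near $(\G\cup W_0\cup\partial W)\times[0,1]$. Let $\sigma$ be its restriction to the top. Then $\sigma(D_i)=D_i$.

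The $i$-th concordance, capped by $\Delta_i\times\{0,1\}$, represents $b_i$ in $H_{s+1}(R,F)$. Applying $\Theta^{-1}$, which acts trivially on this module, we find $b_i=[\Delta_i-\sigma^{-1}\Delta_i]$, for a suitable orientation of $\Delta_i$. A cycle $z$ of $(\kappa(R),W_0)$ misses $\Delta_i$, so $\sigma z\cdot\Delta_i=-z\cdot b_i$. Let $c_i$ be the meridian $s$-sphere of $D_i$, with $c_i\cdot\Delta_i=1$. Since $\sigma z$ is homologous to $z$ in $(R,W_0)$,
\begin{equation}\label{eq:slide}
\sigma z=z-\sum_i(z\cdot b_i)\,c_i\qquad\text{in }H_s(R\setminus\textstyle\bigcup D_i,W_0).
\end{equation}

Let $R'$ be the complement in $R$ of an open regular neighbourhood of $\bigcup D_i$ that misses $\sigma\kappa(R)$. It is the boundary connected sum of $R$, with small half-balls removed, and of copies of $S^s\times B^{s+1}$ with cores $c_i$. By general position, represent the $a_i$ by disjoint embedded spheres in the open collar between $\kappa(F^\circ)$ and $F^\circ$. Their normal block bundles are stably trivial, because $W\subset\R^d$ and $\pi_s\mathrm{BPL}\to\pi_s\mathrm{BTOP}$ is injective. Having rank $s+1$, they are trivial.

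Hence there is an embedding $\iota\colon R'\to R\setminus F$ that equals $\kappa$ on the first summand, runs along thin tubes in the collar, and maps the other summands onto neighbourhoods of these spheres, with $\iota_*c_i=a_i$. Put $j=\iota\sigma\kappa$. It equals $\kappa^2$ near $\G\cup W_0\cup\partial W$ and maps $R^\circ$ into $R^\circ$. By \eqref{eq:dual} and \eqref{eq:slide}, $j_*=0$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:pump}}
Let $R$ and $j$ be as in Lemma \ref{lem:self}.

\emph{Step 1: We find a product region between $j^q(R)$ and $R$, for some $q$.} Let $R_\infty$ be the interior of the direct limit of the maps $j\colon R\to R$, with stages $R_1\subset R_2\subset\cdots$. Identify $R_2$ with $R$ and $R_1$ with $j(R)$. In $R$, choose a closed subgraph $A^-$ of a continuous function on $V$, and a slightly larger open subgraph $U^-$. Both functions are to be constant near $\partial V$, with values above the top of $j(R)$ there. They descend to the level of $W_0$ within a collar of $\partial V$ over which $j$ is vertical. Let $U^+=R_\infty\setminus R_1$, and let $A^+\subset U^+$ be the complement of $R_1$ together with a thin open outer collar. Then $\inte A^-\cup\inte A^+$ has compact complement in $R_\infty$.

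Since $j_*=0$, the inclusion $U^-\subset R_\infty$ is a homotopy equivalence. In particular the Kirby--Siebenmann class of $R_\infty$ vanishes, and we give $R_\infty$ a PL structure. The pair $(R_\infty\setminus A^-,U^-\setminus A^-)$ has trivial homotopy groups. The pair $(R_\infty\setminus A^+,U^+\setminus A^+)$ is homotopy equivalent to $(R,F)$, so it is $2$-connected.

We use the engulfing theorem and the stretching argument of Stallings \cite{St}. The theorem says that if $U$ is open in a PL $d$-manifold $O$ without boundary, $(O,U)$ is $i$-connected and $i\leq d-3$, then a closed $i$-dimensional subpolyhedron $P$ with $P\setminus U$ compact lies in the image of $U$ under a compactly supported homeomorphism.

Triangulate $R_\infty$ so that all but finitely many simplices lie in $A^-$ or in $A^+$. Let $P$ be the complex generated by the remaining ones. The theorem gives compactly supported homeomorphisms $h_\pm$ such that $h_-(U^-)$ contains $A^-\cup P^{(d-3)}$, and $h_+(U^+)$ contains $A^+$ and the dual $2$-skeleton of $P$. Consider the subcomplex formed by $P^{(d-3)}$ and the simplices in $A^-$. It lies in $h_-(U^-)$, and its complementary complex in the barycentric subdivision lies in $h_+(U^+)$. Stretching along the join lines between the two, we get a compactly supported $h_0$ with $h_0h_-(U^-)\cup h_+(U^+)=R_\infty$. Thus $h_+^{-1}h_0h_-(U^-)\supset R_1$.

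These homeomorphisms are supported in the interior of a finite stage, which we now identify with $R$. Under this identification $U^-$ is again a subgraph of the same kind. We have shown that there are $q\geq1$, a level $y_0$, and a homeomorphism $h$ compactly supported in $\inte W$, such that
\[j^q(R)\subset h(\{y<y_0\}),\qquad h(\{y\leq y_0\})\subset R\setminus F.\]
Here and below, all sets are taken in $W$.

\emph{Step 2: We turn $j^q$ into a translation near this level.} Replace $e$ by $h^{-1}e$ and put $J=h^{-1}j^qh$. Over a collar of $\partial V$ that $\G$ avoids, $J$ is vertical, and no other point is mapped over this collar. Conjugate $J$ by a compactly supported change of the coordinate $y$ that takes $y_0$ to $\tau$. Near $\G$ this change agrees with a homeomorphism compactly supported in $\inte W$, which we apply to $e$. Then interpolate linearly over the collar, so that $J=S^{-1}$ near $\partial W$. For a small $\eta<\tau/4$, we now have an embedding
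\[J\colon\{y<\tau+2\eta\}\to\{y<\tau-2\eta\}\]
that respects $e$.

The embedding $\varphi=J\circ S$ of $\{y<2\eta\}$ is the identity near $\partial W$ and near $y=-\e$. Let $\omega$ be a vertical homeomorphism, compactly supported in $\inte W\cap\{y<2\eta\}$, that moves $\{y\leq\eta\}$ into the set where $\varphi$ is the identity. Define $\chi$ by
\[\chi^{-1}=(\varphi\omega^{-1}\varphi^{-1})\circ\omega,\]
where the first factor is extended by the identity. Then $\chi$ is compactly supported in $\inte W\cap\{y<\tau-2\eta\}$, and $\chi^{-1}=\varphi$ on $\{y\leq\eta\}$. Hence, on $\{y<\tau+\eta\}$,
\[\chi J\chi^{-1}=\chi\varphi S^{-1}\chi^{-1}=(\chi S)^{-1}.\]
The left side respects $\chi\circ e$. So $p=\chi S$ respects $\chi\circ e$ on $\{y<\eta\}$. Taking for $\theta$ the composition of all the homeomorphisms applied to $e$, we obtain the lemma. \qed

\end{document}
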